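# K-theoretic quasimorphisms and Hofer geometry beyond Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using equivariant K-theory, we construct homogeneous quasimorphisms on the group of Hamiltonian diffeomorphisms of $\mathbb CP^n$ and compute superheavy sets for them. For $n\ge 24$ they detect an interval of non-displaceable coisotropic submanifolds, none of which is heavy for Floer homology over any field, or for its $p$-adic refinements. Consequently Hofer's metric on $\mathrm{Ham}(\mathbb CP^n)$ has an infinite-dimensional quasi-flat on which all these Floer spectral invariants are uniformly bounded.

## 1. Introduction

A function $\mu$ on a group is a *homogeneous quasimorphism* if $\mu(fg)-\mu(f)-\mu(g)$ is bounded and $\mu(f^k)=k\mu(f)$ for all $k\in\mathbb Z$. Such a function is invariant under conjugation and additive on commuting elements. On groups of Hamiltonian diffeomorphisms, the Hofer Lipschitz ones yield both lower bounds for Hofer's metric and intersection theorems.

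Complex projective space is the basic example. Givental [Gi90] constructed a quasimorphism from generating functions and ordinary cohomology, and Entov–Polterovich [EP03] constructed one from Floer homology. Answering a question of Polterovich–Wu, Kawamoto [Ka22] showed that the three idempotents of the quantum cohomology of $\mathbb CP^2$ over the universal Novikov field give the same quasimorphism. The characteristic of the ground field does matter, by Kawamoto–Shelukhin [KS24]. Recently Sun [Su26] added a multiple of the $p$-adic valuation to the action filtration, and obtained an interval of quasimorphisms joining characteristic $0$ to characteristic $2$.

All of these come from ordinary homology. Generalized cohomology has been applied to the Arnold conjecture [AB21] and to Hamiltonian fibrations [AMS21]. We show that it also detects large-scale features of Hofer's metric on $\mathrm{Ham}(\mathbb CP^n)$ which the Floer invariants above miss.

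## 2. Main results

A line in $\mathbb CP^n$ has area $1$, and $\kappa=1/(n+1)$. For a functional $\zeta$, a closed set $\Sigma$ is *superheavy* if $\zeta(H)\le\max_\Sigma H$ for all functions $H$. It is *heavy* if $\zeta(H)\ge\min_\Sigma H$ for all $H$.

### 2.1. Homogeneous quasimorphisms

Let $\mathcal O$ be the ring of integers of a finite totally ramified extension of $\mathbb Q_p$. Call $\xi\in\mathcal O$ *admissible* if it is congruent to $1$ modulo the maximal ideal and is not a root of unity. Normalize the valuation by $v(1-\xi)=1$ and put
$$e(k)=v(1-\xi^k).$$

Let $\mathbb CP^n=X_0\supset X_1\supset\dots\supset X_r$, with $r\le n-2$, where $X_j$ is a transverse hypersurface section of $X_{j-1}$ of degree $k_j$. Biran's decomposition (Section 3.2) gives a Hamiltonian $T^r$-action on an open subset of $\mathbb CP^n$. Its moment map $(I_1,\dots,I_r)$ is proper onto $\{I_j\ge0,\ \sum k_jI_j<1\}$.

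**Theorem 1.** *Each admissible $\xi$ defines a functional $\zeta_\xi$ on time-dependent Hamiltonians of $\mathbb CP^n$ with the following properties.*

1. *On mean-normalized Hamiltonians it is a homogeneous quasimorphism of $\widetilde{\mathrm{Ham}}(\mathbb CP^n)$. It satisfies $\int\min H_t\,dt\le\zeta_\xi(H)\le\int\max H_t\,dt$, and it vanishes if $H$ is supported in a displaceable open set.*
2. *Every difference $\zeta_\xi-\zeta_{\xi'}$ descends to $\mathrm{Ham}(\mathbb CP^n)$ and is bounded by the Hofer norm. The two primes may differ.*
3. *If $\sum k_je(k_j)<n+1$, then the fibre $\{I_j=\kappa\,e(k_j),\ 1\le j\le r\}$ is $\zeta_\xi$-superheavy.*

### 2.2. Comparison with Floer homology

For a prime $p$ and $\eta\ge0$, let $s_{p,\eta}$ be Sun's spectral invariant of the unit and $\zeta_{p,\eta}$ its homogenization. These include the classical invariants over every field (Section 3.4). In view of [Ka22, KS24, Su26], the uniqueness problem for quasimorphisms now takes the following form.

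**Question 2.** Do the $\zeta_{p,\eta}$ account for all Hofer Lipschitz quasimorphisms on $\mathrm{Ham}(\mathbb CP^n)$? Must a subgroup on which all $s_{p,\eta}$ are uniformly bounded have finite Hofer diameter?

Both answers are negative. Take for $X_1$ the quadric $\{\sum z_i^2=0\}$ and for $X_2$ a quartic section of it. Write $(I,J)=(I_1,I_2)$, and put
$$U=\Big\{I>\kappa,\ \ J-\kappa>\tfrac{4n}{n-1}(I-\kappa),\ \ 2I+4J<1\Big\},\qquad \Sigma_c=\{I=2\kappa,\ J=c\kappa\}.$$
The interval $\mathcal I=\big(5+\tfrac4{n-1},\tfrac{n-3}4\big)$ is non-empty for $n\ge24$. For $c\in\mathcal I$, the set $\Sigma_c$ is a closed coisotropic submanifold of $U$.

**Theorem 3.** *Let $n\ge24$.*

1. *Every $\Sigma_c$ with $c\in\mathcal I$ is non-displaceable. For a dense set of $c$, it is $\zeta_\xi$-superheavy for some $\xi$.*
2. *Every time-dependent Hamiltonian $H$ with compact support in $U$ satisfies $-1\le s_{p,\eta}(H)\le0$ for all $p$ and $\eta$. In particular, no $\Sigma_c$ with $c\in\mathcal I$ is heavy for any $\zeta_{p,\eta}$.*

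### 2.3. Application

**Theorem 4.** *Let $n\ge24$ and let $\mathcal I'\Subset\mathcal I$ be an open interval. There is a linear map $g\mapsto H_g$ from $C_c^\infty(\mathcal I')$ to a space of commuting mean-normalized functions on $\mathbb CP^n$ such that*
$$\|g\|_\infty\le d_{\rm Hof}(\mathrm{id},\phi_{H_g})\le2\|g\|_\infty,\qquad |s_{p,\eta}(H_g)|\le1\ \text{ for all }p,\eta .$$
*The quasimorphisms $\zeta_\xi-\zeta_{\xi'}$ span an infinite-dimensional space on this subgroup, whereas every $\zeta_{p,\eta}$ vanishes on it.*

**Remark 5.** We do not know whether the new quasimorphisms are $C^0$-continuous, as those of [Ka22] are. Bulk-deformed spectral invariants and the spectral norm over $\mathbb Z$ are not covered by Theorem 3(2). We do not claim that the bound $n\ge24$ is optimal.

### 2.4. Strategy of the proof and structure of the paper

We carry out Givental's construction with an index for which the Euler class of a line of weight $k$ has size $e(k)$. That K-theory can sharpen Borsuk–Ulam type bounds is classical; see [St89].

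To locate superheavy sets, we adjoin a coordinate $y$ of weight $k$. A Hamiltonian isotopy exchanges $y$ with the normal coordinate of a hypersurface of degree $k$, so the two must have the same size. Passing to a larger toric space is an idea of Borman [Bo12].

Floer homology is $\mathbb Z$-graded, and the corresponding Euler class there is $k$ times the hyperplane class. These two facts give a linear inequality between $I$ and $J$. The numbers $e(2)$ and $e(4)$ violate it when $\xi$ is $2$-adically close to $\sqrt{-1}$.

Section 3 collects the results we quote. Sections 4.1–4.4 prove Theorem 1, and Sections 4.5–4.6 prove Theorems 3 and 4.

## 3. Preliminaries

### 3.1. Homogeneous Hamiltonians and quasi-states

On a Hermitian vector space we use $X_H=i\nabla H$. The function $\rho(z)=\pi|z|^2$ generates $z\mapsto e^{2\pi it}z$. Let $\mathbb C_k$ be the line on which $S^1$ acts with weight $k\ge1$. For $V=\bigoplus\mathbb C_{k_i}$ put
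$$Q=\sum k_i\rho(z_i),\qquad e(V)=\sum e(k_i).$$
We write $S(V)$ for the unit sphere and $R_\theta$ for the flow of $Q$.

Let $\mathcal P(V)$ be the space of smooth $S^1$-invariant functions on $V\setminus0$ which are homogeneous of degree $2$. Time-dependent elements of $\mathcal P(V)$ generate exactly the symplectic isotopies commuting with $S^1$ and with scaling. Their homotopy classes with fixed ends form a group $\mathcal G(V)$. Restriction identifies $\mathcal P(V)$ with the smooth invariant functions on any level set of $Q$.

A *quasi-state* is a monotone functional $\zeta$ with $\zeta(1)=1$ which is linear on Poisson commuting functions. It is Lipschitz for the uniform norm, so it extends to continuous functions. We use two elementary facts.

* If commuting functions on an open set define a proper map $\Psi$ to a space $P$, then $g\mapsto\zeta(g\circ\Psi)$, for compactly supported $g$, is a Radon measure on $P$ of mass at most $1$.
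* A closed set $\Sigma$ is superheavy if and only if each of its neighbourhoods supports a smooth $G$ with $0\le G\le1$ and $\zeta(G)=1$. For the "if" direction, bound $H$ by $\max_\Sigma H+\varepsilon+C(1-G)$.

### 3.2. Biran's decomposition

Let $X\subset\mathbb CP^n$ be a smooth complete intersection. Let $D=\{f=0\}$ be a transverse section of degree $k$ and of complex dimension at least $2$. Write $\hat X\subset\mathbb C^{n+1}\setminus0$ for the cone over $X$ and $h_X=Q|_{\hat X}$.

Let $\alpha$ be the standard contact form on $\{h_X=1\}$ and let $\vartheta=\arg f/2\pi$. Then $\lambda=\alpha-d\vartheta/k$ descends to a Liouville form on $X\setminus D$. Its Liouville vector field is a positive multiple of the gradient of $-\log\|f\|$, and its flow $L^t$ is complete in negative time. The *skeleton* $\Delta$ is the compact invariant set of points whose forward trajectories stay away from $D$.

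Biran's theorem [Bi01], in the form stated in [BC01], identifies $X\setminus\Delta$ with the standard symplectic disc bundle over $D$ with fibres of area $1/k$. This bundle is the reduction of $\hat D\times\mathbb C_k$ at level $1$. Since $D$ is simply connected, the identification lifts to a symplectomorphism
$$\hat X\setminus\hat\Delta\cong\hat D\times\mathbb C_k,\qquad h_X=h_D+k\rho(w),\tag{1}$$
which commutes with $S^1$ and with scaling, and takes $\hat D$ to $\hat D\times0$.

Iterating gives an open subset $\hat X_r\times\mathbb C_{k_1}\times\dots\times\mathbb C_{k_r}$ of $\mathbb C^{n+1}$. We define $I_j=\rho(w_j)/Q$. The skeleton of the quadric in Section 2.2 is $\mathbb RP^n$.

### 3.3. Generating functions

The following set-up is standard [Gi90, Th98, Al22]. A homogeneous equivariant symplectomorphism which is $C^1$-close to the identity on $S(V)$ has the form
$$\Phi_f:\ w-\tfrac i2\nabla f(w)\longmapsto w+\tfrac i2\nabla f(w)$$
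for a unique small $f\in\mathcal P(V)$. The gradient of $f$ is Lipschitz on all of $V$. For the flow of $H$ from time $t$ to time $t+\delta$, one has $f=\delta H_t+O(\delta^2)$ on $S(V)$.

A fine subdivision of an isotopy thus gives a tuple $\sigma=(f_1,\dots,f_m)$ with endpoint $\Phi_\sigma=\Phi_{f_m}\cdots\Phi_{f_1}$. With $v_{m+1}=v_1$, put
$$F_\sigma(v_1,\dots,v_m)=\sum_{j=1}^m\Big(\tfrac12\omega(v_j,v_{j+1})-f_j\big(\tfrac{v_j+v_{j+1}}2\big)\Big).$$
For odd $m$, differentiation gives the following.

* **(G1)** Critical points of $F_\sigma$ correspond to fixed points of $\Phi_\sigma$. If $0$ is the only fixed point, then $0$ is a regular value of $F_\sigma$ on the sphere.
* **(G2)** Critical points of $F_\sigma(q,\cdot)$ correspond to solutions of $z+\Phi_\sigma(z)=2q$, and non-degenerate ones to non-degenerate solutions. The function $F_\sigma$ is smooth near those with $z\ne0$.
* **(G3)** If $V=\mathbb C$ and the steps are rotations of total angle $2\pi\theta$, with $\theta\notin\mathbb Z$, then $F_\sigma$ is a non-degenerate Hermitian form of index $\frac{m-1}2+\lceil\theta\rceil$.

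For (G3), deform to equal steps. The Fourier modes $|l|\le\frac{m-1}2$ then diagonalize $F_\sigma$, with the signs of $\tan(\pi l/m)-\tan(\pi\theta/m)$.

### 3.4. Spectral invariants

We follow the conventions of [Su26]. The Floer cochain complex of $\mathbb CP^n$ is generated over $\mathbb Z$ by capped orbits $x$, with action $\mathcal A(x)=\int H\,dt+\int_{\rm cap}\omega$. For a small Morse function the degree is the Morse index. Attaching a line adds $1$ to the action and $2(n+1)$ to the degree.

For a quantum cohomology class $a$, define $s_{p,\eta}(H;a)$ as the supremum of
$$\min_{c_x\ne0}\big(\mathcal A(x)+\eta\operatorname{ord}_pc_x\big)$$
over the cocycles $\sum c_xx$ with $c_x\in\mathbb Q_p$ which represent $a$. We omit $a$ when $a=1$, and write $u$ for the hyperplane class.

* **(S1)** The invariant $s=s_{p,\eta}$ is monotone and Lipschitz in $H$. It satisfies $s(H\#K;a*b)\ge s(H;a)+s(K;b)$ and $s(H;c\,u^{(n+1)j})=s(H)+\eta\operatorname{ord}_pc+j$. See [Su26, Theorem 2.4].
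* **(S2)** The limit $\zeta_{p,\eta}(H)=\lim s(mH)/m$ is a quasi-state, and $\zeta_{p,\eta}-1\le s\le\zeta_{p,\eta}$. See [Su26, Section 3.1], where this is deduced from Theorem 2.4 by an argument independent of $p$.
* **(S3)** For $\eta=0$ one gets the usual invariant in characteristic $0$, and for $\eta\ge1-\kappa$ the usual invariant over $\mathbb F_p$ [Su26, Theorem 1.1]. Field extensions do not change these [KS24].
* **(S4)** For $p=2$, every smooth function has a $\zeta_{2,\eta}$-superheavy level set. This is the superheavy fibre theorem of [Su26, Sections 3.2–3.3], which adapts [MSV24].
* **(S5)** Over $\mathbb F_2$, the set $\mathbb RP^n$ is superheavy [EP09].

Using only integral cocycles, with $\eta=0$, defines $s_{\mathbb Z}(H;a)$. It is Lipschitz in $H$ and lies in the action spectrum [KS24]. By definition, $s_{\mathbb Z}\le s_{p,\eta}$.

### 3.5. K-theory with coefficients in $\mathcal O$

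Let $KU_p$ be $p$-complete K-theory, and let $R$ be the function spectrum $F(B(S^1\times S^1)_+,KU_p)$. It is a commutative ring spectrum with homotopy in even degrees, and $\pi_0R=\mathbb Z_p[[x,x']]$. The second circle acts trivially on all our spaces and only supplies the variable $x'$. The Euler class of $\mathbb C_k$ is $1-(1-x)^k$.

Send $x$ to $1-\xi$ and $x'$ to a uniformizer $\varpi$. This is a surjection $\pi_0R\to\mathcal O$ of regular local rings, so its kernel is generated by a regular sequence. By Angeltveit [An08, Section 3], the quotient of an even commutative ring spectrum by a regular sequence admits the structure of an $A_\infty$-algebra over it. We obtain an associative $R$-algebra $A$ with $\pi_*A=\mathcal O[\beta^{\pm1}]$, where $|\beta|=2$.

For a finite based $S^1$-complex $Y$, let $C(Y)$ be the $R$-module of reduced Borel $KU_p$-cochains. The cross product
$$C(Y)\otimes_RC(Y')\to C(Y\wedge Y')\tag{2}$$
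is an equivalence. It is one for $Y=S^0$, and hence for $Y=S^{\mathbb C_k}$ by the Thom isomorphism. The cofibre sequence $S(\mathbb C_k)_+\to S^0\to S^{\mathbb C_k}$ gives it for all orbits, and induction on cells gives it in general.

## 4. Proofs

### 4.1. The index

Let $K$ be a finite $S^1$-complex without fixed points, and let $\tilde K$ be the cofibre of $K_+\to S^0$. Define $\operatorname{ind}K$ as the valuation of the ideal
$$\ker\big(\mathcal O\to\pi_0(C(K_+)\otimes_RA)\big)=\operatorname{im}\big(\pi_0(C(\tilde K)\otimes_RA)\to\mathcal O\big).$$
An equivariant map $K\to L$ gives $\operatorname{ind}K\le\operatorname{ind}L$. By the Gysin sequence, $\pi_*(C(S(V)_+)\otimes_RA)$ is the quotient of $\mathcal O[\beta^{\pm1}]$ by $\prod(1-\xi^{k_i})\neq 0$. It therefore lies in even degrees, and $\operatorname{ind}S(V)=e(V)$.

**Lemma 6.** *The join satisfies $\operatorname{ind}(K*L)=\operatorname{ind}K+\operatorname{ind}L$.*

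*Proof.* We have $\widetilde{K*L}\simeq\tilde K\wedge\tilde L$. By (2), we must find the image in $\mathcal O$ of the tensor product over $A$ of the two maps
$$C(\tilde K)\otimes_RA\to A,\qquad A\otimes_RC(\tilde L)\to A.$$
Finitely generated graded $\pi_*A$-modules are sums of cyclic modules of projective dimension at most one. Hence each source is a finite sum of shifts of $A$ and of cofibres $A/\varpi^j$.

Any module map from a shift of $A/\varpi^j$ to $A$ is zero on homotopy groups. On a summand of the tensor product involving such a cofibre, our map factors through a map of this kind, so the summand contributes nothing. On a product of free summands, the map is multiplication by the product of two elements of $\pi_*A$. The image is thus the product of the two ideals. $\square$

For an arbitrary $S^1$-space without fixed points, take the supremum of the indices of the finite complexes mapping to it. For invariant open subsets of a sphere,
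$$\operatorname{ind}(O_1\cup O_2)\le\operatorname{ind}O_1+\operatorname{ind}O_2.\tag{3}$$
Indeed, a partition of unity maps any compact invariant subset of the union to a join of finite complexes contained in $O_1$ and $O_2$.

For a continuous invariant $2$-homogeneous function $F$ on a representation $W$, let $i(F)$ be the index of $\{F<0\}\cap S(W)$.

**Lemma 7.**

1. *If $F\ge G$, then $i(F)\le i(G)$.*
2. *One has $i(F\oplus G)=i(F)+i(G)$.*
3. *For a subrepresentation $W'$, one has $i(F|_{W'})\le i(F)\le i(F|_{W'})+e(W/W')$.*
4. *The index is constant in a continuous family of $C^1$ functions having $0$ as a regular value on $S(W)$.*

*Proof.* Part (1) is monotonicity.

For (2), the set $\{F\oplus G<0\}$ contains the join of the two negative sets, and is covered by $\{F<0\}$ and $\{G<0\}$. Apply Lemma 6 and (3).

For (3), cover $\{F<0\}$ by $\{F\circ\mathrm{pr}_{W'}<0\}$ and $W\setminus W'$.

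For (4), let $F$ be a member of the family. For small $\delta>0$, an invariant pseudo-gradient flow pushes $\{F<\delta\}$ into $\{F<-\delta\}$ on the sphere. The negative sets of nearby members lie between these two sets. $\square$

### 4.2. Proof of Theorem 1, Part 1: construction and descent

For a tuple $\sigma$ of length $m$, put $\nu(\sigma)=i(F_\sigma)-m\,e(V)/2$. In this subsection, "bounded" means bounded by a constant depending only on $V$ and $\xi$.

**Proposition 8.** *There is a homogeneous quasimorphism $\mu$ on $\mathcal G(V)$ at bounded distance from $\nu$. Write $\zeta_V(H)$ for its value on the isotopy generated by $H$. Then:*

1. *$\zeta_V\big(\sum\theta_i\rho(z_i)\big)=\sum\theta_ie(k_i)$.*
2. *If $H\le K$, then $\zeta_V(H)\le\zeta_V(K)$.*
3. *$\zeta_V(H)=0$ if $H$ is supported in an invariant open cone displaced by an element of $\mathcal G(V)$.*
4. *For autonomous $H$, the continuous extension satisfies $\zeta_{V\oplus\mathbb C_k}(H\circ\mathrm{pr}_V)=\zeta_V(H)$.*

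*Proof.* Let $\sigma$ have length $m$. The restriction of $F_{\sigma\tau}$ to $\{v_1=v_{m+1}=0\}$ is the direct sum of the restrictions of $F_\sigma$ and $F_\tau$ to $\{v_1=0\}$. Lemma 7 gives
$$|\nu(\sigma\tau)-\nu(\sigma)-\nu(\tau)|\le2e(V).\tag{4}$$
By the Fourier computation in (G3), a tuple of zeros has $|\nu|\le e(V)$. So appending any number of zeros changes $\nu$ by a bounded amount.

For a given endpoint $\Phi$ and almost every small $\theta$, the map $R_\theta\Phi$ fixes only $0$. To see this, append the step $R_\theta$ to a tuple for $\Phi$, and a zero if needed to make the length odd. Near a non-zero critical point, the resulting function $F_\theta$ is smooth and $\partial_\theta F_\theta<0$. The equation $F_\theta(v)=0$ therefore defines $\theta$ locally as a smooth function of $v$. The exceptional $\theta$ are critical values of these functions, and Sard's theorem applies.

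Now consider a continuous family of tuples with constant endpoint. After appending such an $R_\theta$, the value of $\nu$ is constant by (G1) and Lemma 7(4). By (4), $\nu$ varies by a bounded amount in the original family.

After padding with zeros, two fine subdivisions of one isotopy are joined by such a family: interpolate the subdivision times linearly. The same holds for isotopies homotopic with fixed ends. Thus $\nu$ defines a quasimorphism on $\mathcal G(V)$ up to bounded error, and we let $\mu=\lim_l\nu(\sigma^l)/l$.

Part (1) follows from (G3).

For (2), suppose first that $H<K$. The steps of a fine subdivision are then ordered in the same way, and Lemma 7(1) applies. In general, replace $K$ by $K+\varepsilon Q$, and use (1) and the fact that the flow of $Q$ is central.

For (3), let $g$ displace the cone, and choose $\theta$ so that $R_\theta g$ fixes only $0$. Let $\Phi^t$, $t\ge0$, be the iterated isotopy of $H$. Then $R_\theta g\Phi^t$ fixes only $0$ for every $t$. By (G1), Lemma 7(4) and (4), $\nu$ is bounded on all iterates.

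For (4), let $K\in\mathcal P(V\oplus\mathbb C_k)$ satisfy $K<H\circ\mathrm{pr}_V$ on the sphere. The steps of a fine subdivision for $K$ are bounded by $f_j\circ\mathrm{pr}_V$, where the $f_j$ are the steps for $H$. Lemma 7(1),(2) give $\zeta_{V\oplus\mathbb C_k}(K)\le\zeta_V(H)$. The case $K>H\circ\mathrm{pr}_V$ is the same. $\square$

From now on we regard elements of $\mathcal P(V)$ as functions on
$$\mathcal S_V=\Big\{Q=\sum k_ie(k_i)\Big\}.$$
By (1) and (2), $\zeta_V$ is then a quasi-state on invariant functions.

For $V=\mathbb C^{n+1}$ with all weights $1$, we have $\mathcal S_V/S^1=\mathbb CP^n$. Define $\zeta_\xi(H)=\kappa\,\zeta_V(Q\cdot H)$. On autonomous $H$ this is the quasi-state just described. Lifting mean-normalized Hamiltonians by $H\mapsto Q\cdot H$ is a homomorphism $\widetilde{\mathrm{Ham}}(\mathbb CP^n)\to\mathcal G(V)$. Theorem 1(1) follows.

*Proof of Theorem 1(2).* The Hofer bound follows from Theorem 1(1) once the difference descends. A Hamiltonian loop lifts to a path ending at some $R_\theta$, and the value of $\mu$ on the flow of $Q$ does not depend on $\xi$. It therefore suffices to show that, when $\Phi_\sigma=\mathrm{id}$ and $m$ is odd, $\nu(\sigma)$ is independent of $\xi$ up to bounded error.

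Put $G_q=F_\sigma(q,\cdot)$. By (G2), $G_q$ has exactly one critical point. It is $0$ for $q=0$, and it is non-degenerate for $q\ne0$, say of index $d$. By continuation, the Conley index of $0$ for the negative gradient flow of $G_0$ has the integral homology of $S^d$. By homogeneity, this index is the unreduced suspension of the negative set $K$ of $G_0$ on the sphere. Hence $K$ is a homology $(d-1)$-sphere.

Since $0$ is a regular value, $K$ is equivalent to a finite free $S^1$-complex. The Gysin sequence shows that $d$ is even and that $H^*(K/S^1;\mathbb Z)$ is a truncated polynomial ring of rank $d/2$ on the Euler class. The Atiyah–Hirzebruch spectral sequence collapses, so $C(K_+)\simeq R/x^{d/2}$. Thus $i(G_0)=d/2$ for every $\xi$. By Lemma 7(3), $i(F_\sigma)$ differs from this by at most $n+1$. $\square$

### 4.3. A superheavy torus

Proposition 8(1) gives only the mean values of the functions $\rho(z_i)$. We now show that these functions are concentrated at their means. Families of Hermitian forms were used in a similar way in [Gi95].

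**Proposition 9.** *The torus $\{\rho(z_i)=e(k_i)\}\subset\mathcal S_V$ is $\zeta_V$-superheavy.*

*Proof.* The functions $\rho(z_i)$ define a probability measure on a simplex, with barycentre $(e(k_i))_i$. We must show that it is a point mass. Let $\ell=\sum a_i\rho(z_i)$ with $\sum a_ie(k_i)\le0$. It suffices to prove that $\zeta_V(H)\le0$ whenever $H<\max(\ell,0)$.

Let $T$ be a positive integer, and let $\sigma$ divide the flow of $TH$ into a large odd number $m$ of equal steps. Each step is at most $\max(T\ell/m,0)$. For $s\in[0,1]^m$, let $F_s$ be the Hermitian form associated with the tuple $(s_jT\ell/m)_j$. Then $F_\sigma\ge\min_sF_s$. Since $F_s$ is affine in $s$, an invariant partition of unity gives an equivariant map
$$\{F_\sigma<0\}\longrightarrow Z=\{(s,v):F_s(v)<0\}.$$
Here and below $v$ lies on the unit sphere.

Put $\tau(s)=\frac Tm\sum s_j$. The total rotation number $\theta_i(s)$ in the coordinate $z_i$ equals $a_i\tau(s)+o(1)$ as $m\to\infty$. Cover the cube by the convex sets $B_j=\{|\tau-j|<1\}$, for $0\le j\le T$. Choose $\Theta^j_i\in\frac12+\mathbb Z$ with
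$$a_ij+|a_i|+1\le\Theta^j_i\le a_ij+|a_i|+2.$$
Then $\Theta^j\ge\theta(s)$ on $B_j$, coordinate by coordinate.

For $\Theta\ge\theta(s)$, define $F_s^\Theta$ by increasing the rotation number of every step in the coordinate $z_i$ by $(\Theta_i-\theta_i(s))/m$. This form is at most $F_s$ and decreases with $\Theta$. Put
$$M_j=\{s\in B_j,\ F^{\Theta^j}_s(v)<0\},\qquad N_j=\{s\in B_j\cap B_{j+1},\ F_s^{\min(\Theta^j,\Theta^{j+1})}(v)<0\}.$$
By (G3) these forms are non-degenerate. So each $M_j$ and $N_j$ is equivariantly homotopy equivalent to the sphere of a representation, and
$$\operatorname{ind}M_j=\tfrac{m-1}2e(V)+\sum_i\lceil\Theta^j_i\rceil e(k_i)\le\tfrac m2e(V)+C,$$
with $C$ independent of $j$, $m$ and $T$.

Let $M$ be the union of the double mapping cylinders of the inclusions $M_j\leftarrow N_j\to M_{j+1}$. Map $Z$ equivariantly to $M$ as follows: use $M_j$ where $|\tau-j|\le\frac13$, and traverse the cylinder on $N_j$ as $\tau$ runs from $j+\frac13$ to $j+\frac23$.

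The cohomology of each $N_j$ with coefficients in $A$ is even. By Mayer–Vietoris, the degree zero cohomology of $M$ therefore injects into the sum of those of the $M_j$. Hence $\operatorname{ind}M=\max_j\operatorname{ind}M_j$, and $\nu(\sigma)\le C$. Divide by $T$ and let $T\to\infty$. $\square$

**Corollary 10.** *If an invariant closed set $\Sigma\subset\mathcal S_V$ is superheavy, then so is $\Sigma\times\{\rho(y)=e(k)\}\subset\mathcal S_{V\oplus\mathbb C_k}$.*

*Proof.* Let $G$ be supported near $\Sigma$, with $0\le G\le1$ and $\zeta_V(G)=1$. Let $\chi$ be a cut-off function of $\rho(y)$, equal to $1$ near $e(k)$. The function $G\circ\mathrm{pr}_V$ is the sum of the smooth function $\chi\cdot(G\circ\mathrm{pr}_V)$ and a term bounded in absolute value by $C(1-\chi)$. The function $1-\chi$ commutes with the first summand, and $\zeta(1-\chi)=0$ by Proposition 9. Proposition 8(4) now gives $\zeta(\chi\cdot(G\circ\mathrm{pr}_V))=1$.

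As the supports of $G$ and $\chi$ shrink, these functions are supported arbitrarily close to the product set, and their maxima tend to $1$. The argument of Section 3.1 applies. $\square$

### 4.4. Proof of Theorem 1, Part 2: the superheavy fibre

We use the notation of Section 3.2.

**Lemma 11.** *Let $0<kb<a$, and let $N$ be the reduction of $\hat X\times\mathbb C_k$ at level $q=a+kb$. The compact subset $\{z\in\hat\Delta,\ \rho(y)=b\}$ of $N$ is displaceable by a compactly supported Hamiltonian isotopy.*

*Proof.* Away from $D$, use the invariant coordinate $y'=e^{-2\pi i\vartheta}y$. Let $\lambda_0$ be the standard Liouville form of $\mathbb C$. On the level set,
$$h_X\alpha+\lambda_0(y)=\tfrac qk\,d\vartheta+\big(q-k\rho(y')\big)\lambda+\lambda_0(y').$$
So this part of $N$ is $(X\setminus D)\times B$, where $B$ is the open disc of area $q/k$, with symplectic form $d\big((q-k\rho)\lambda+\lambda_0\big)$.

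The map $(x,y')\mapsto\big(L^{\log(1-k\rho(y')/q)}x,\ y'\big)$ is a symplectic open embedding into $(X\setminus D)\times B$ with the product form $q\,d\lambda+d\lambda_0$. Its image contains $\Delta\times B$, and our subset becomes $\Delta\times\{\rho=b\}$.

Since $2b<q/k$, this circle is displaceable inside $B$. Multiply a displacing Hamiltonian by a cut-off equal to $1$ near $\Delta$. $\square$

*Proof of Theorem 1(3).* We work on $\mathcal S=\{Q=n+1\}\subset\mathbb C^{n+1}$ and use induction on $j$, the case $j=0$ being trivial. Suppose that
$$\Sigma^j=\{\rho(w_i)=e(k_i),\ i\le j\}\subset\mathcal S$$
is superheavy. Put $X=X_j$, $D=X_{j+1}$, $k=k_{j+1}$ and $b=e(k)$. On $\Sigma^j$ we have $h_X=a$, where $a=n+1-\sum_{i\le j}k_ie(k_i)>kb$.

Adjoin a coordinate $y\in\mathbb C_k$, and let $\zeta'$ be the quasi-state on the corresponding level set $\mathcal S'$. By Corollary 10, $\Sigma'=\Sigma^j\times\{\rho(y)=b\}$ is superheavy.

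Let $w$ be the coordinate given by (1). On the open subset of $\mathcal S'$ where $w$ is defined, the commuting functions $\rho(w),\rho(y),\rho(w_1),\dots,\rho(w_j)$ give a proper map onto a simplex with the face $\{h_D=0\}$ removed. Let $\mathfrak m$ be the measure which $\zeta'$ defines there. Since $\Sigma'$ is superheavy, $\mathfrak m$ is carried by the segment
$$\rho(y)=b,\qquad\rho(w_i)=e(k_i)\quad(i\le j).$$

The coordinates $w$ and $y$ have the same weight. Hence $U(2)$ acts on $(w,y)$, commuting with $S^1$. Choose a quadratic Hamiltonian whose time-one map exchanges $w$ and $y$. Cut it off by a function of the conserved quantities $\rho(w)+\rho(y)$ and $\rho(w_i)$. This realizes the exchange, over any given compact set, by an element of $\mathcal G(\mathbb C^{n+1}\oplus\mathbb C_k)$. By conjugation invariance, $\mathfrak m$ is symmetric in $\rho(w)$ and $\rho(y)$. It is therefore carried by the single point of the segment where $\rho(w)=b$.

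It remains to show that no mass is lost on the skeleton. Let $K\subset\Sigma'$ be the set where the $\hat X$-component lies in $\hat\Delta$. Lift the Hamiltonian of Lemma 11 to a homogeneous function on $\hat X\times\mathbb C_k$, and cut it off by a function of the conserved quantities $\rho(w_i)$. The result displaces a neighbourhood of $K$.

Choose a cut-off function $\gamma$ of $\rho(y),\rho(w_1),\dots,\rho(w_j)$ which equals $1$ on $\Sigma'$. Choose a cut-off function $\chi$ of $h_D$ which vanishes near $0$ and equals $1$ for $h_D\ge\delta$, and extend it by zero over the skeleton. If $\delta$ and the support of $\gamma$ are small, then $\gamma(1-\chi)$ has displaceable support. It commutes with $\gamma\chi$, so
$$1=\zeta'(\gamma)=\zeta'(\gamma\chi)=\int\gamma\chi\,d\mathfrak m .$$
Thus $\mathfrak m$ is a unit point mass.

Finally, let $G$ be a function of $\rho(w),\rho(w_1),\dots,\rho(w_j)$ on $\mathcal S$, with $0\le G\le1$, equal to $1$ on $\Sigma^{j+1}$ and supported near it. By Proposition 8(4),
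$$\zeta_\xi(G)=\zeta'(G\circ\mathrm{pr})\ge\int\gamma\chi\cdot(G\circ\mathrm{pr})\,d\mathfrak m=1 .$$
So $\Sigma^{j+1}$ is superheavy. Since $I_i=\kappa\rho(w_i)$ on $\mathcal S$, this proves the theorem. $\square$

### 4.5. Proof of Theorem 3

Extend $(I,J)$ continuously to $\mathbb CP^n$, by $I=\frac12$ on $\mathbb RP^n$ and $J=(1-2I)/4$ wherever $J$ was undefined. Its image is a closed triangle.

Suppose a smooth function $g$ on the triangle is constant near the vertex $I=\frac12$ and independent of $J$ near the edge $2I+4J=1$. Then $g(I,J)$ is smooth. Such functions commute, and they are dense in the continuous functions on the triangle. Hence each $\zeta_{p,\eta}$ defines a probability measure $\mathfrak m_{p,\eta}$ on the triangle.

**Lemma 12.** *One has $\zeta_{p,\eta}(I)\le\kappa+\eta\operatorname{ord}_p2$ and $\zeta_{p,\eta}(J)\le\kappa+\eta\operatorname{ord}_p4$.*

*Proof.* Suppose that a smooth function $H\ge0$ has the following properties:

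* its only critical values are $0$ and some $c\in(0,1)$;
* it has no non-constant closed orbit of period at most $1$;
* the integral class $ku$ vanishes on $\{H>0\}$.

We claim that $\zeta_{p,\eta}(H)\le\kappa+\eta\operatorname{ord}_pk$.

Choose a Morse function $f$ with $|f+H|<c/3$. Then $ku$ has an integral Morse cocycle supported in $\{f\ge-c/3\}$. For small $t>0$, the Floer complex of $tf$ is its Morse complex, so $s_{\mathbb Z}(-tH;ku)\ge-2tc/3$.

For $0<t\le1$, this invariant lies in the spectrum $\{0,-tc\}+\mathbb Z$, and it tends to $0$ with $t$. It is therefore $0$ for small $t$, and by continuity for all $t\le1$. Hence $s_{p,\eta}(-H;ku)\ge0$. For $m$ divisible by $n+1$, (S1) gives
$$0\le s_{p,\eta}(-mH;k^mu^m)=s_{p,\eta}(-mH)+m\eta\operatorname{ord}_pk+m\kappa,$$
which proves the claim.

We now approximate $J$ uniformly by such functions, with $k=4$. For small $\delta>0$, put
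$$H=\varphi\Big(\min\nolimits_\delta\big(J,\ \tfrac{1-2I}4-\delta\big)\Big).$$
Here $\min_\delta\le\min$ is a concave smoothing with non-negative partial derivatives adding up to $1$. It equals $\min$ when the arguments differ by at least $\delta/2$, and both derivatives are positive otherwise. The function $\varphi$ is smooth, vanishes on $(-\infty,0]$, has $0<\varphi'<1$ on $(0,1]$, and is $\delta$-close to the identity there.

Then $H$ is smooth, and $H\to J$ as $\delta\to0$. Its flow rotates $w_1$ and $w_2$ by less than one full turn in unit time. A positive critical value occurs only where $I=0$ and $\partial_JH=0$, and it equals $\varphi(\frac14-\delta)$. The cone over $\{H>0\}$ lies in $(\hat X_1\setminus\hat X_2)\times\mathbb C_2$, where the quartic gives an equivariant map to $\mathbb C_4\setminus0$. So $4u$ vanishes on $\{H>0\}$.

For $I$, use $H=\varphi(\min_\delta(I,\frac12-\delta))$ and $k=2$. $\square$

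The next lemma rests on the comparison of action and index near a divisor, as in [BSV22].

**Lemma 13.** *The measure $\mathfrak m_{p,\eta}$ is carried by $\{I\ge\kappa\}$. For $0\le\eta\le1-\kappa$,*
$$\zeta_{2,\eta}(I)\ge\kappa+\tfrac{n-1}{2n}\,\eta .$$

*Proof.* Let $g$ be smooth, concave, non-decreasing and constant near $\frac12$. Consider a one-periodic orbit of $t\,g(I)$, for $t>0$, capped inside a fibre of the disc bundle or by a point. Its action is $t(g-Ig')$.

The linearized flow is a rotation of the normal direction composed with a shear. So the degree of any nearby orbit of a small non-degenerate perturbation is $-2tg'$, up to an error bounded in terms of $n$. The quantity $\mathcal A-\frac\kappa2\deg$ does not depend on the capping. Up to a bounded error it equals
$$t\big(g(I)+g'(I)(\kappa-I)\big)\ge t\,g(\kappa),$$
by concavity. Thus every generator of degree $0$ has action at least $tg(\kappa)-C$, with $C$ independent of $t$.

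Representing the unit by an integral cocycle gives $\zeta_{p,\eta}(g(I))\ge g(\kappa)$. Letting $g$ tend to $\min(I,\kappa)$ proves the first assertion.

For the second, put $\eta_1=1-\kappa$ and $r=\eta/\eta_1$. For each term of a cocycle over $\mathbb Q_2$,
$$\mathcal A+\eta\operatorname{ord}_2=(1-r)\mathcal A+r(\mathcal A+\eta_1\operatorname{ord}_2).$$
Therefore $\zeta_{2,\eta}(g(I))\ge(1-r)g(\kappa)+r\,\zeta_{2,\eta_1}(g(I))$. By (S3) and (S5), the last value is $g(\frac12)$. Let $g$ tend to the identity, and note that $(\frac12-\kappa)/(1-\kappa)=\frac{n-1}{2n}$. $\square$

*Proof of Theorem 3(2).* We show that $\mathfrak m_{p,\eta}$ gives no mass to the region defining $U$.

If $p$ is odd, the measure is carried by $\{I\ge\kappa\}$, and $I$ has mean at most $\kappa$. So it is carried by $\{I=\kappa\}$.

If $p=2$, we may assume $\eta\le1-\kappa$ by (S3). By (S4) the measure is a point mass, necessarily at $(\zeta_{2,\eta}(I),\zeta_{2,\eta}(J))$. By Lemmas 12 and 13, this point satisfies
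$$J-\kappa\le2\eta\le\tfrac{4n}{n-1}(I-\kappa).$$

Now let $H$ have compact support in $U$. Then $|H_t|\le G$ for a smooth function $G$ of $(I,J)$ with compact support in $U$, and $\zeta_{p,\eta}(\pm G)=0$. Monotonicity and (S2) give $-1\le s_{p,\eta}(H)\le0$. A function $G$ of this kind which equals $1$ on $\Sigma_c$ shows that $\Sigma_c$ is not heavy. $\square$

*Proof of Theorem 3(1).* For $l\ge 2$, let $\mathcal O$ be generated over $\mathbb Z_2$ by the $2^l$-th roots of unity. It contains $\mathbf i=\sqrt{-1}$. In terms of a uniformizer $\varpi$, the elements $1\pm\mathbf i$ have order $N=2^{l-2}$, and $2$ has order $2N$.

For an integer $s>N$ with $s\ne2N$, put $\xi=\mathbf i+\varpi^s$. The elements $\xi\pm1$ have order $N$, the element $\xi-\mathbf i$ has order $s$, and $\xi+\mathbf i$ has order $\min(s,2N)$. The difference of two distinct $2$-power roots of unity has order $2N$ or at most $N$, so $\xi$ is admissible. Factoring $1-\xi^2$ and $1-\xi^4$ gives
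$$e(2)=2,\qquad e(4)=2+\frac{s+\min(s,2N)}N .$$

As $l$ and $s$ vary, the values $c=e(4)$ are dense in $(4,\infty)$. For $c\in\mathcal I$ we have $2e(2)+4e(4)=4+4c<n+1$. So $\Sigma_c$ is $\zeta_\xi$-superheavy by Theorem 1(3).

A superheavy set has no displaceable neighbourhood, by Theorem 1(1). Displaceability of $\Sigma_c$ is an open condition on $c$, so no $\Sigma_c$ with $c\in\mathcal I$ is displaceable. $\square$

### 4.6. Proof of the application

*Proof of Theorem 4.* The push-forward of the volume under $(I,J)$ has a smooth positive density in the open triangle. Choose a smooth function $\chi(I,J)$, compactly supported in the region defining $U$, with $|\chi|\le1$. We require that, for every $c\in\mathcal I'$, it equals $1$ at $(2\kappa,c\kappa)$ and has zero integral against this density along the line $J=c\kappa$. Put
$$H_g=g(J/\kappa)\,\chi(I,J).$$
These functions commute, have zero mean and have oscillation at most $2\|g\|_\infty$. Theorem 3(2) bounds their spectral invariants, and applied to their multiples it gives $\zeta_{p,\eta}(H_g)=0$.

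Take $\xi'=4\in\mathbb Z_3$. It has $e(2)=1$, so $\{I=\kappa\}$ is $\zeta_{\xi'}$-superheavy, and $\zeta_{\xi'}(H_g)=0$. If $\Sigma_c$ is $\zeta_\xi$-superheavy and $c\in\mathcal I'$, then
$$(\zeta_\xi-\zeta_{\xi'})(\phi_{H_g})=g(c).$$
These functionals of $g$ are linearly independent for distinct $c$. By Theorem 1(2), $|g(c)|\le d_{\rm Hof}(\mathrm{id},\phi_{H_g})$ for a dense set of $c$, which is the required lower bound. $\square$
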